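\documentclass[12pt]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsfonts,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand\sA{{\mathcal A}}
\newcommand\sV{{\mathcal V}}
\newcommand\sF{{\mathcal F}}
\newcommand\pp{{\mathbb{P}}}
\newcommand\zz{{\mathbb{Z}}}
\newcommand\qq{{\mathbb{Q}}}
\newcommand\rr{{\mathbb{R}}}
\newcommand\cc{{\mathbb{C}}}
\newcommand\hh{{\mathbb{H}}}
\newcommand\an{{\mathrm{an}}}
\newcommand\reg{{\mathrm{reg}}}

\DeclareMathOperator{\gdeg}{gdeg}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Sp}{Sp}
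\DeclareMathOperator{\GSp}{GSp}

\title[Gauss degree and moduli]{Bounding moduli by the Gauss degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every abelian variety is a quotient of a Jacobian, but the genus needed is poorly understood. We show that a Hodge generic family of $g$-dimensional quotients of Jacobians of genus $h$ has $O(g\log h)$ moduli. More generally, a Hodge generic family has at most $g(1+2\log_2\delta)$ moduli if its members contain a proper positive-dimensional subvariety of Gauss degree $\delta$. The same bound holds in terms of Euler characteristics of perverse sheaves. In particular, all proper positive-dimensional subvarieties of a very general abelian variety have Gauss degree exponential in $g$. The proof counts the vertices of a tropical curve.
\end{abstract}

\maketitle

\section{Gauss degree}

A classical way to study an abelian variety is to present it as a quotient of a Jacobian, or of the Albanese variety of some variety of smaller dimension. One then wants to know how many moduli can be reached with varieties of bounded complexity. In this note, we show that the number of moduli grows only logarithmically with the complexity. We work over $\cc$, and subvarieties are closed and irreducible.

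Let $A$ be an abelian variety of dimension $g\geq 2$, and let $V=H^0(A,\Omega^1_A)$. We measure a subvariety of $A$ by the following invariant, see \cite{FK, We}.

\begin{defn}
For a subvariety $X\subsetneq A$, let $\Lambda_X\subset A\times\pp(V)$ be the closure of the set of pairs $(x,[\xi])$ such that $x\in X_\reg$ and $\xi$ vanishes on $T_xX$. It is irreducible of dimension $g-1$. The \textbf{Gauss degree} $\gdeg(X)$ is the degree of the projection $\Lambda_X\to\pp(V)$, taken to be zero if this map is not dominant. We set $\gdeg(A)=0$.
\end{defn}

Thus $\gdeg(X)$ counts the zeros on $X_\reg$ of a general holomorphic 1-form on $A$. It is at most $2h-2$ for a curve of geometric genus $h$, and it equals $g!$ for a smooth theta divisor. Curves of minimal genus on a very general abelian variety were studied by Bardelli, Ciliberto and Verra \cite{BCV}, and by Pirola, who proved a quadratic bound.

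\begin{theorem}{\cite{Pi}}\label{pirola}
Every curve on a very general principally polarized abelian variety of dimension $g\geq4$ has geometric genus greater than $g(g-1)/2$.
\end{theorem}

Complete intersections give an upper bound of factorial size, and the gap is emphasized in \cite[Question 1.1]{Ts}. Recently, Engel and Schreieder bounded the \emph{degree} of such curves exponentially from below, see \cite[\S4]{Al}. This does not bound the genus, since a curve of given genus has images of arbitrarily large degree under isogenies.

The problem has a natural form for families. Denote by $\sA_g$ the moduli space of principally polarized abelian varieties of dimension $g$. A point of $\sA_g$ is \textbf{Hodge generic} if its Mumford--Tate group is $\GSp_{2g}$. A subvariety $Z\subset\sA_g$ is Hodge generic if its very general point is. This holds whenever the monodromy of $Z$ is Zariski dense in $\Sp_{2g}$, and it excludes families of products.

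\begin{question}\label{question}
Let $Z\subset\sA_g$ be Hodge generic. How large can $\dim Z$ be if the very general member of $Z$ contains a curve of genus $h$, or more generally a proper positive-dimensional subvariety of Gauss degree $\delta$?
\end{question}

For curves, counting parameters gives $\dim Z\leq 3h-3$, which says nothing once $h$ exceeds about $g^2/6$. Our main result applies to subvarieties of every dimension, with arbitrary singularities. Set
$$
N(r)=2^{r/2-1}\sqrt{r+1}.
$$

\begin{theorem}\label{main}
Let $2\leq r\leq g$, and let $Z\subset\sA_g$ be a Hodge generic subvariety with
$$
\dim Z\geq rg-\binom r2.
$$
If $A$ is a very general member of $Z$, then every subvariety $X\subset A$ with $0<\dim X<g$ satisfies $\gdeg(X)\geq N(r)$.
\end{theorem}

Since Gauss degrees are bounded by Euler characteristics of perverse sheaves, we obtain bounds on the number of moduli in topological terms.

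\begin{cor}\label{moduli}
Let $Z\subset\sA_g$ be Hodge generic, and let $\delta\geq2$. Suppose that the very general member $A$ of $Z$ satisfies one of the following conditions.
\begin{enumerate}[(a)]
\item It contains a subvariety $X$ with $0<\dim X<g$ and $\gdeg(X)\leq\delta$.
\item It is a quotient of the Jacobian of a curve of genus $h$, with $2h-2\leq\delta$.
\item It carries a perverse sheaf of Euler characteristic at most $\delta$ which is not locally constant on the complement of any finite set.
\item There is a morphism $Y\to A$, neither constant nor surjective, from a smooth projective variety whose Betti numbers sum to at most $\delta$.
\end{enumerate}
Then
$$
\dim Z\leq g\,(1+2\log_2\delta).
$$
\end{cor}

The Jacobian locus, with $\delta=2g-2$, and $\sA_g$ itself, with $\delta=g!$, show that at both ends of the range this answers Question \ref{question} up to a factor $O(\log g)$. The case $r=g$ of Theorem \ref{main} replaces the bound of Theorem \ref{pirola} by an exponential one, and extends it to all dimensions. We do not determine where the true minimum lies between $N(g)$ and $g!$.

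The proof first specializes to products, as in \cite{Vo}, and then degenerates to a torus. Maximal degenerations were used in \cite{EGS} to study curve classes on very general abelian varieties. Our way of cutting up a tropical curve is modeled on the floor decompositions of Brugall\'e and Mikhalkin \cite{BM}.

\section{Polar curves}

In this section we replace a subvariety by curves that behave well under specialization and projection. We then deduce Theorem \ref{main} and Corollary \ref{moduli} from Proposition \ref{example}, which is proved in the last two sections. For the specialization of Gauss degrees themselves, see \cite{CK}.

From now on we add a level 3 structure, so that $\sA_g$ carries a universal family. Let $\sV_g\to\sA_g$ be the vector bundle of triples $(A,\xi_0,\xi_1)$, where $\xi_0$ and $\xi_1$ are holomorphic 1-forms on $A$. We write $\theta_A$ for the class of the polarization. If $A$ is Hodge generic, then $A$ is simple and the class of every curve on $A$ is a multiple of $\theta_A^{g-1}$.

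\begin{defn}
A \textbf{polar curve} of type $(d,D,h)$ for $(A,\xi_0,\xi_1)$ is a stable map $(f,t)\colon C\to A\times\pp^1$ of genus $h$, with $\deg t=d$ and $\deg f^*\theta_A=D>0$, such that $f_*[C]$ is a multiple of $\theta_A^{g-1}$ and
\begin{equation}\label{relation}
t_0\,f^*\xi_0+t_1\,f^*\xi_1=0 \quad\text{in } H^0(C,\omega_C\otimes t^*\mathcal O(1)),
\end{equation}
where $t=[t_0:t_1]$.
\end{defn}

Let $Y_g(d,D,h)\subset\sV_g$ be the set of triples which admit a polar curve of type $(d,D,h)$. It is Zariski closed. Indeed, the stack of stable maps of given genus and degrees is proper over $\sV_g$, see \cite{AO}. On this stack the condition on $f_*[C]$ is open and closed. Condition \eqref{relation} is closed, because the universal curve is flat with reduced fibers.

Let $Z_g(d,D,h)\subset\sA_g$ be the set of points over which the whole fiber of $\sV_g$ lies in $Y_g(d,D,h)$. It is also closed, since $\sV_g\to\sA_g$ is an open map.

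\begin{lemma}\label{polar}
Let $A$ be Hodge generic, and let $X\subset A$ be a subvariety with $0<\dim X<g$. Then $A\in Z_g(d,D,h)$ for some type with $d\leq\gdeg(X)$.
\end{lemma}

\begin{proof}
Let $\Lambda^\circ\subset\Lambda_X$ be the part lying over $X_\reg$. A form $\xi$ restricts to zero on the fiber of $\Lambda^\circ$ over $[\xi]$, viewed as a subset of $A$. As $A$ is simple, no nonzero 1-form restricts to zero on a curve. So these fibers are finite, and $\Lambda_X\to\pp(V)$ is dominant. Over a dense open set $U\subset\pp(V)$ this map is finite \'etale of degree $\gdeg(X)$, and its source lies in $\Lambda^\circ$.

The differential of $\Lambda^\circ\to X_\reg$ is nowhere zero. Hence, for a general line $L\subset\pp(V)$, some component of the preimage of $L\cap U$ is not contracted in $A$. Let $C$ be its smooth projective model. If $L$ is parametrized by $[t_0\xi_0+t_1\xi_1]$, then \eqref{relation} holds by the definition of $\Lambda_X$. So $C\to A\times L$ is a polar curve with $d\leq\gdeg(X)$. The countably many closed sets $Y_g(d,D,h)$ with $d\leq\gdeg(X)$ therefore cover a dense open subset of $V\times V$, and one of them contains $V\times V$.
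\end{proof}

Next we look for members of $Z$ with a general factor of dimension $r$. Let $q\colon\hh_g\to\sA_g$ be the uniformization by the Siegel upper half-space. We use the following case of the Ax--Schanuel theorem.

\begin{theorem}{\cite[Theorem 1.1]{MPT}}\label{AS}
Let $W\subset\hh_g$ be an algebraic subvariety of codimension $c$, and let $Z\subset\sA_g$ be a subvariety. If an analytic component of $W\cap q^{-1}(Z)$ has dimension greater than $\dim Z-c$, then its image lies in a proper weakly special subvariety of $\sA_g$.
\end{theorem}

The next lemma follows by the argument used for typical Hodge loci in \cite{ES, KU}.

\begin{lemma}\label{factor}
Let $Z$ be as in Theorem \ref{main}. There is a nonempty subset $U\subset\sA_r$, open in the analytic topology, such that every $B\in U$ is a quotient of a member of $Z$.
\end{lemma}

\begin{proof}
Put $c=rg-\binom r2$, and let $p\colon\hh_g\to\hh_r\times\cc^{r(g-r)}$ send a matrix to its first $r$ rows. The target has dimension $c$. Choose a smooth point $\tau_0$ of $q^{-1}(Z)$ with Hodge generic image, and $\gamma_0\in\Sp_{2g}(\rr)$ with $\gamma_0\tau_0=iI$. The fiber $W$ of $p\gamma_0$ through $\tau_0$ is algebraic of codimension $c$. The adjoint group of $\GSp_{2g}$ is simple, so the only proper weakly special subvariety through $q(\tau_0)$ is this point itself. Since $\dim Z\geq c$, Theorem \ref{AS} shows that $W\cap q^{-1}(Z)$ has dimension at most $\dim Z-c$ at $\tau_0$.

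We can thus find a closed ball $S\subset q^{-1}(Z)$ of complex dimension $c$, centered at $\tau_0$, which meets $W$ only at $\tau_0$. The holomorphic map $p\gamma_0|_S$ has positive topological degree over $y_0=p(iI)$. This degree is unchanged by small perturbations. So if $\gamma\in\Sp_{2g}(\qq)$ is close to $\gamma_0$, then $p\gamma(S)$ contains a neighborhood of $y_0$. Hence for every $\sigma\in\hh_r$ near $iI$ there is $\tau\in S$ such that $\gamma\tau$ is block diagonal with first block $\sigma$. The abelian variety with period matrix $\sigma$ is then an isogeny factor of $q(\tau)$.
\end{proof}

\begin{prop}\label{example}
For all $r\geq2$ and $D\geq1$, there is a triple $(B,\xi_0,\xi_1)\in\sV_r$ with the following property. If $f\colon C\to B$ is a nonconstant map from a smooth connected projective curve, and $\deg f^*\theta_B\leq D$, then $f^*\xi_1\neq0$ and the rational function $f^*\xi_0/f^*\xi_1$ has degree at least $N(r)$.
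\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{polar}, it suffices to show that $Z\subset Z_g(d,D,h)$ implies $d\geq N(r)$. Assume this inclusion, and take $U$ as in Lemma \ref{factor}.

Let $(B,\xi_0,\xi_1)\in\sV_r$, with $B\in U$ Hodge generic. Choose a surjection $\pi\colon A\to B$ with $A\in Z$, and a polar curve of type $(d,D,h)$ for $(A,\pi^*\xi_0,\pi^*\xi_1)$. Since $\pi^*\theta_B\cdot\theta_A^{g-1}>0$, one of its components is not contracted in $B$. The normalization of this component is a polar curve for $(B,\xi_0,\xi_1)$, of some type $(d',D',h')$ with $d'\leq d$. The points of $\sA_r$ which are not Hodge generic form a countable union of proper subvarieties. By Baire's theorem, it follows that $Y_r(d',D',h')=\sV_r$ for a single type with $d'\leq d$.

In particular, the triple given by Proposition \ref{example} for $r$ and $D'$ has a polar curve $(f,t)$ of this type. On a component which $f$ does not contract, \eqref{relation} gives $f^*\xi_0/f^*\xi_1=-t_1/t_0$. Therefore $N(r)\leq d'\leq d$.
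\end{proof}

\begin{proof}[Proof of Corollary \ref{moduli}]
Assume (a), and let $r=\lfloor2\log_2\delta\rfloor+1$. Then $r\geq3$ and $N(r)\geq2^{r/2}>\delta$. We get $\dim Z\leq rg$, by Theorem \ref{main} if $r\leq g$, and trivially otherwise.

It remains to see that each of the other conditions implies (a). For (b), take the image of the curve in $A$. For (c), let $\sF$ be the perverse sheaf, and let $\sum_Xn_X[T_X^*A]$ be its characteristic cycle. The coefficients $n_X$ are nonnegative, and by \cite[Theorem 1.3]{FK},
$$
\chi(A,\sF)=\sum_Xn_X\gdeg(X).
$$
If only $A$ and points occurred in the sum, $\sF$ would be locally constant outside a finite set. So some $X$ with $0<\dim X<g$ occurs, and $\gdeg(X)\leq\chi(A,\sF)$.

For (d), let $X$ be the image of $Y$. The same formula applied to the intersection complex gives $\gdeg(X)\leq\chi(A,\IC_X)$, as in \cite[Theorem 1.4]{BW} for tori. By the decomposition theorem \cite{BBD}, a shift of $\IC_X$ is a summand of the direct image of $\cc_Y$. Hence $\chi(A,\IC_X)\leq\dim H^*(Y,\cc)\leq\delta$.
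\end{proof}

\section{Tropical curves}

We now prove the combinatorial statement behind Proposition \ref{example}. Fix $r\geq2$ and $D\geq1$, and put $\eta=(100rD)^{-2}$. Choose a real symmetric $r\times r$ matrix $Q$ such that the terms of the sequence
\begin{equation}\label{sequence}
1=Q_{11},\ \ Q_{22},Q_{21},\ \ Q_{33},Q_{32},Q_{31},\ \ \ldots,\ \ Q_{rr},\ldots,Q_{r1}
\end{equation}
are positive and linearly independent over $\qq$, and each term is at most $\eta$ times the square of the preceding one. Then $Q_{ji}\leq\eta Q_{jj}$ for $i\neq j$, so $Q$ is positive definite.

\begin{defn}\label{tropical}
A \textbf{tropical curve} is a finite connected graph $\Gamma$ with at least one edge, together with a length $\ell_e>0$ for each edge and a slope $b_e\in\zz^r\setminus\{0\}$, which changes sign with the orientation of $e$. We require the following.
\begin{enumerate}[(i)]
\item At each vertex the outgoing slopes sum to zero.
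\item For an integral 1-chain $\gamma=\sum\gamma_ee$, put $x(\gamma)=\sum\gamma_e\ell_eb_e\in\rr^r$. If $\gamma$ is a cycle, then $x(\gamma)=Q\,n(\gamma)$ with $n(\gamma)\in\zz^r$.
\item $\sum_e\ell_eb_{e,j}^2\leq DQ_{jj}$ for $j=1,\ldots,r$.
\end{enumerate}
A \textbf{corner} is a vertex at which the slopes are not all parallel.
\end{defn}

\begin{prop}\label{corners}
Every tropical curve has at least $N(r)$ corners.
\end{prop}

The proof needs some notation and two lemmas. The \emph{level} of an edge $e$ is the largest $j$ with $b_{e,j}\neq0$. A \emph{path} is a walk without repeated edges. We write $n_{\leq j}$ and $n_{<j}$ for the corresponding initial parts of a vector $n$, and put $s_j=Q_{j1}/10$.

\begin{lemma}\label{scales}
Let $1\leq j\leq r$.
\begin{enumerate}[(a)]
\item A path $\gamma$ with no edge of level $j$ has $|x_j(\gamma)|\leq s_j$.
\item Let $\gamma$ be a cycle which is a sum of at most four paths. If $n_{\leq j}(\gamma)=0$, then $|x_j(\gamma)|\leq s_j$. Otherwise $|x_j(\gamma)|\geq9s_j$.
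\item A cycle $\gamma$ with no edge of level $j$ has $n_{\leq j}(\gamma)=0$. In particular, a cycle with no edge of level $r$ has $n(\gamma)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Only edges of level greater than $j$ contribute, so we may assume $j<r$. By (iii), their total length is at most $D\sum_{k>j}Q_{kk}\leq2D\eta Q_{j1}^2$. By (iii) and the Cauchy--Schwarz inequality,
$$
|x_j(\gamma)|\leq(2D\eta Q_{j1}^2)^{1/2}(DQ_{jj})^{1/2}\leq s_j.
$$

(b) Let $n=n(\gamma)$. As the slopes are integral, (iii) gives $|(Qn)_i|\leq4DQ_{ii}$ for all $i$. If $|n_i|$ is maximal, then $|(Qn)_i|\geq|n_i|Q_{ii}/2$. So all entries of $n$ are at most $8D$ in absolute value. If $n_{\leq j}=0$, then $|(Qn)_j|\leq8Dr\eta Q_{j1}\leq s_j$. Otherwise, let $i\leq j$ be the largest index with $n_i\neq0$. All other entries of $Q$ which occur in $(Qn)_j$ come after $Q_{ji}$ in \eqref{sequence}. Hence $|(Qn)_j|\geq(1-8Dr\eta)Q_{ji}\geq9s_j$.

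(c) Decompose $\gamma$ into simple cycles, and apply (a) and (b).
\end{proof}

A \emph{$j$-cluster} is a connected component of the union of the edges of level at least $j$. Thus $\Gamma$ is the only $1$-cluster. The \emph{children} of a $j$-cluster are the $(j+1)$-clusters contained in it.

A \emph{marking} of a $j$-cluster $S$ is a nonempty set $P$ of vertices of $S$ with the following property. For distinct $p,p'\in P$, there are walks $\alpha$ and $\beta$ from $p$ to $p'$ such that the edges of $\alpha$ have level less than $j$, the walk $\beta$ lies in $S$, and
\begin{equation}\label{marking}
n_{<j}(\alpha-\beta)\neq0.
\end{equation}
By Lemma \ref{scales}(c), this vector does not depend on the choice of $\alpha$ and $\beta$. A single vertex is always a marking. Markings nearly double in size from one level to the next.

\begin{lemma}\label{doubling}
Let $j<r$, and let $S$ be a $j$-cluster with a marking of size $m$. Then for some $c\geq1$ there are $c$ distinct children of $S$ with markings of sizes $m_1,\ldots,m_c$, where
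$$
m_1+\cdots+m_c\geq\max(2,\,2m-c).
$$
\end{lemma}

\begin{proof}
A \emph{segment} is a nonempty path in $S$ made of edges of level $j$, all traversed with $b_{e,j}>0$, whose endpoints lie in children and whose interior vertices do not. A walk along edges of level $j$ with $b_{e,j}>0$ never returns to a vertex, by Lemma \ref{scales}(c) and because $j<r$. So the endpoints of a segment are distinct. Moreover, by (i), every vertex of $S$ outside the children lies in the interior of a segment.

Call a segment $\sigma$ \emph{trivial} if its endpoints lie in the same child, and $n_{\leq j}(\sigma-\beta)=0$ for a path $\beta$ joining them in that child. In this case $x_j(\sigma)\leq2s_j$, by Lemma \ref{scales}(a) and (b). The endpoints of a nontrivial segment either lie in different children or form a marking of one child.

\smallskip
Suppose first that $m=1$. We must find a nontrivial segment. For $k\geq j$, the chain $z_k=\sum_{e\subset S}b_{e,k}\,e$ is a cycle by (i). For distinct $k,l\geq j$ we have $x_l(z_k)=x_k(z_l)$, that is,
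$$
\sum_iQ_{li}\,n_i(z_k)=\sum_iQ_{ki}\,n_i(z_l).
$$
The only term of \eqref{sequence} common to both sides is $Q_{kl}$. By linear independence, $n(z_k)$ is $a$ times the $k$-th basis vector, with $a$ independent of $k\geq j$. Since $x_k(z_k)=\sum_{e\subset S}\ell_eb_{e,k}^2$ is positive for some $k\geq j$, we have $a>0$.

Now $z_j$ is a sum of simple cycles whose edges are traversed with $b_{e,j}>0$. One of them has $n_j\neq0$. It contains an edge of level $r$ by Lemma \ref{scales}(c), so it consists of segments and of edges of children. If all these segments were trivial, we could replace them by paths in children without changing $n_j$. This would contradict Lemma \ref{scales}(c).

\smallskip
Now let $P$ be a marking of size $m\geq2$. We assign one or two \emph{successors} to each $p\in P$. If $p$ lies in a child, its successor is $p$. Otherwise choose a segment through $p$. If it is nontrivial, both endpoints are successors of $p$. If it is trivial, only its final endpoint is.

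Let $u$ and $u'$ be successors of distinct $p,p'\in P$, and suppose that they lie in the same child. Let $\mu$ and $\mu'$ be the paths from $p$ to $u$ and from $p'$ to $u'$ along the chosen segments, which may be empty. Let $\alpha$ be a path from $p$ to $p'$ with edges of level less than $j$, and let $\beta'$ be a path from $u$ to $u'$ in the child. The walk $\alpha'=-\mu+\alpha+\mu'$ has edges of level at most $j$, and
$$
\gamma:=\alpha'-\beta'=\alpha-(\mu+\beta'-\mu')
$$
has $n_{<j}(\gamma)\neq0$ by \eqref{marking}. It follows that $u\neq u'$, since otherwise we could take $\beta'$ empty and contradict Lemma \ref{scales}(c). So all successors are distinct, and those in any one child form a marking of it.

Finally, $p$ and $p'$ cannot both have a single successor. Otherwise $x_j(\mu)$ and $x_j(\mu')$ would lie between $0$ and $2s_j$. Since $x_j(\alpha)=0$ and $|x_j(\beta')|\leq s_j$, we would get $|x_j(\gamma)|<9s_j$, against Lemma \ref{scales}(b). Therefore, if $c$ children contain successors, at most $c$ elements of $P$ have a single successor. The number of successors is then at least $2m-c$, and it is also at least $m\geq2$.
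\end{proof}

\begin{proof}[Proof of Proposition \ref{corners}]
Put $w(1)=1$ and $w(m)=\sqrt{2m-2}$ for $m\geq2$. We first check that, in the situation of Lemma \ref{doubling},
\begin{equation}\label{weights}
w(m_1)+\cdots+w(m_c)\geq\sqrt2\,w(m).
\end{equation}
This is clear for $m=1$, so let $m\geq2$. Squaring shows that $w(a)+w(b)\geq w(a+b+1)$ unless $\{a,b\}=\{1,2\}$. If $c=2$ and $\{m_1,m_2\}=\{1,2\}$, then $m=2$ and \eqref{weights} holds. In every other case with $c\geq2$, we can apply the inequality to two of the terms, and then add the remaining terms one at a time. This gives
$$
\sum_iw(m_i)\geq w\Big(\sum_im_i+c-1\Big)\geq w(2m-1)=\sqrt2\,w(m),
$$
which is also valid for $c=1$.

We claim that a $j$-cluster $S$ with a marking of size $m$ contains at least
$$
2^{(r-j)/2}\,w(m)\,\sqrt{(r+1)/2}
$$
corners of $\Gamma$. The case $j=m=1$ is the proposition. Distinct children are disjoint, so by Lemma \ref{doubling} and \eqref{weights} it is enough to treat $j=r$.

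By (i), an $r$-cluster $S$ contains a simple cycle $\gamma$ with $x_r(\gamma)>0$. Then $n=n(\gamma)$ is nonzero. If $v\in\qq^r$ satisfies $v^TQn=0$, then $v_in_k+v_kn_i=0$ for all $i,k$ by linear independence, and hence $v=0$. So the slopes along $\gamma$ span $\qq^r$, and $\gamma$ passes through at least $r$ corners. Also, if $m\geq2$, each marked vertex lies on an edge of level $r$ and on an edge of smaller level, so it is a corner. Thus $S$ contains at least $M=\max(m,r)$ corners. The claim follows, since $w(m)^2(r+1)/2\leq(M-1)(M+1)<M^2$.
\end{proof}

\section{Degeneration}

It remains to realize $Q$ by an abelian variety, and to show that each corner contributes to the degree of a ratio of 1-forms.

Let $K=\cc((\varepsilon^{\rr}))$ be the field of Hahn series, with $\val(\varepsilon)=1$ and $|\cdot|=\exp(-\val)$. It is complete and algebraically closed, and it has the cardinality of $\cc$. Hence $K\cong\cc$ as abstract fields. Proposition \ref{example} is a purely algebraic statement, so we may prove it over $K$.

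We recall some facts about the Berkovich space $C^\an$ of a smooth connected projective curve over $K$, see \cite{BPR, Th}. It retracts onto a finite connected metric graph $\Sigma$, a skeleton. The complement of the vertices of $\Sigma$ is a disjoint union of open discs and of finitely many open annuli, one for each edge. A unit on such an annulus, with coordinate $u$, has the form $cu^b(1+\phi)$ with $c\in K^*$, $b\in\zz$ and $|\phi|<1$. If $\psi$ is a nonzero analytic function near a vertex $v$, then the outgoing slopes of $\val\psi$ in all directions at $v$ sum to zero. If $\psi$ is defined on a disc attached at $v$, then the slope into this disc is the number of zeros of $\psi$ in it.

\begin{proof}[Proof of Proposition \ref{example}]
Let $Q$ be as in Section 3. The quotient of the analytic torus $(\mathbb G_m^r)^\an$, with coordinates $z_1,\ldots,z_r$, by the lattice $\{\varepsilon^{Qn}:n\in\zz^r\}$ is a principally polarized abelian variety $B$, see \cite{BL}. A theta divisor $\Theta$ is defined by
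$$
\vartheta(z)=\sum_{n\in\zz^r}\varepsilon^{n^TQn/2}z^n,\qquad\text{where}\quad\vartheta(\varepsilon^{Qn}z)=\varepsilon^{-n^TQn/2}z^{-n}\vartheta(z).
$$
Choose $a_0,a_1\in\cc^r\subset K^r$ whose $2r$ entries are algebraically independent over $\qq$, and let
$$
\xi_k=\sum_ia_{k,i}\frac{dz_i}{z_i},\qquad k=0,1.
$$

Let $f\colon C\to B$ be nonconstant, with $\deg f^*\Theta\leq D$. After a translation, $f(C)\not\subset\Theta$. Choose a skeleton $\Sigma$ such that the points of $f^{-1}(\Theta)$ retract to vertices. The map $f$ lifts to the torus over every simply connected open subset of $C^\an$, and there the $z_i$ become units. So $y=(\val z_1,\ldots,\val z_r)$ defines a continuous map $\Sigma\to\rr^r/Q\zz^r$. It is affine on each edge $e$, with slope $b_e\in\zz^r$, and conditions (i) and (ii) of Definition \ref{tropical} hold.

By the functional equation, $F=\val\vartheta(z)+\frac12y^TQ^{-1}y$ is a well-defined function on $\Sigma$. Its second derivative along $e$ is $b_e^TQ^{-1}b_e$. At a vertex $v$, the outgoing slopes of the quadratic term along $\Sigma$ sum to zero, by (i). Those of $\val\vartheta$ sum to minus the degree of the part of $f^*\Theta$ which retracts to $v$. Summing over all vertices, we obtain
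$$
\sum_e\ell_e\,b_e^TQ^{-1}b_e=\deg f^*\Theta.
$$
In particular, some $b_e$ is nonzero. Since $b_{e,j}^2\leq Q_{jj}\cdot b_e^TQ^{-1}b_e$, condition (iii) holds as well. Contracting the edges with $b_e=0$ therefore gives a tropical curve $\Gamma$. By Proposition \ref{corners}, it has at least $N(r)$ corners.

Let $e$ be an edge with $b_e\neq0$. On its annulus, write $z_i=c_iu^{b_{e,i}}(1+\phi_i)$. At points of the open edge we have $|u\,d\phi_i/du|\leq|\phi_i|<1$. Hence
$$
f^*\xi_k=\big(\langle a_k,b_e\rangle+\psi_k\big)\frac{du}{u},
$$
with $|\psi_k|<1$ on the open edge. The complex numbers $\langle a_k,b_e\rangle$ are nonzero, so they have absolute value $1$ in $K$. Thus $f^*\xi_1\neq0$, and the rational function $\rho=f^*\xi_0/f^*\xi_1$ maps the open edge into the open unit disc centered at
$$
\langle a_0,b_e\rangle/\langle a_1,b_e\rangle\in\cc.
$$
By algebraic independence, non-parallel slopes give different centers. The corresponding discs are then different connected components of $(\pp^1)^\an\setminus\{\zeta\}$, where $\zeta$ is the Gauss point.

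Now let $v$ be a corner of $\Gamma$, and let $\Sigma_v\subset\Sigma$ be the connected subgraph contracted to $v$. The union of $\Sigma_v$ with two adjacent open edges of non-parallel slopes is connected, and $\rho$ maps these two edges into different discs. So $\Sigma_v$ contains a point of $\rho^{-1}(\zeta)$. The subgraphs $\Sigma_v$ are disjoint, and $\rho^{-1}(\zeta)$ has at most $\deg\rho$ points. Therefore $\deg\rho\geq N(r)$.
\end{proof}

\begin{thebibliography}{MPT}

\bibitem[AO]{AO} D. Abramovich, F. Oort, \emph{Stable maps and Hurwitz schemes in mixed characteristics}, Contemp. Math. 276 (2001), 89--100.

\bibitem[Al]{Al} N. Alvarado, \emph{Seshadri constants and the degree of curves in abelian varieties}, arXiv:2606.09418.

\bibitem[BPR]{BPR} M. Baker, S. Payne, J. Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, Contemp. Math. 605 (2013), 93--121.

\bibitem[BCV]{BCV} F. Bardelli, C. Ciliberto, A. Verra, \emph{Curves of minimal genus on a general abelian variety}, Compositio Math. 96 (1995), 115--147.

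\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BL]{BL} S. Bosch, W. L\"utkebohmert, \emph{Degenerating abelian varieties}, Topology 30 (1991), 653--698.

\bibitem[BM]{BM} E. Brugall\'e, G. Mikhalkin, \emph{Enumeration of curves via floor diagrams}, C. R. Math. Acad. Sci. Paris 345 (2007), 329--334.

\bibitem[BW]{BW} N. Budur, B. Wang, \emph{Bounding the maximum likelihood degree}, Math. Res. Lett. 22 (2015), 1613--1620.

\bibitem[CK]{CK} G. Codogni, T. Kr\"amer, \emph{Semicontinuity of Gauss maps and the Schottky problem}, arXiv:2010.00053.

\bibitem[EGS]{EGS} P. Engel, O. de Gaay Fortman, S. Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem[ES]{ES} S. Eterovi\'c, T. Scanlon, \emph{Likely intersections}, arXiv:2211.10592.

\bibitem[FK]{FK} J. Franecki, M. Kapranov, \emph{The Gauss map and a noncompact Riemann--Roch formula for constructible sheaves on semiabelian varieties}, Duke Math. J. 104 (2000), 171--180.

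\bibitem[KU]{KU} N. Khelifa, D. Urbanik, \emph{Existence and density of typical Hodge loci}, arXiv:2303.16179.

\bibitem[MPT]{MPT} N. Mok, J. Pila, J. Tsimerman, \emph{Ax--Schanuel for Shimura varieties}, Ann. of Math. 189 (2019), 945--978.

\bibitem[Pi]{Pi} G. P. Pirola, \emph{Abel--Jacobi invariant and curves on generic abelian varieties}, in: Abelian varieties (Egloffstein, 1993), de Gruyter, 1995, 237--249.

\bibitem[Th]{Th} A. Thuillier, \emph{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne. Applications \`a la th\'eorie d'Arakelov}, Thesis, Universit\'e de Rennes 1, 2005.

\bibitem[Ts]{Ts} J. Tsimerman, \emph{Abelian varieties are not quotients of low-dimension Jacobians}, arXiv:2302.05860.

\bibitem[Vo]{Vo} C. Voisin, \emph{Chow rings and gonality of general abelian varieties}, Ann. H. Lebesgue 1 (2018), 313--332.

\bibitem[We]{We} R. Weissauer, \emph{On subvarieties of abelian varieties with degenerate Gauss mapping}, arXiv:1110.0095.

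\end{thebibliography}

\end{document}
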